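\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{coro}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{propos}[subsection]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\torus}{\mathsf M}
\newcommand{\sa}{\mathsf a}
\newcommand{\sbb}{\mathsf b}
\newcommand{\scc}{\mathsf c}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\lip}[1]{\|#1\|_{\mathrm{Lip}}}
\newcommand{\ave}{\frac1{2\pi}\int_0^{2\pi}}

\begin{document}

\title[Pair correlation for flat tori from mixing]{Pair correlation for flat tori from mixing on the modular surface}
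\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lindenstrauss, Mohammadi and Wang proved that the spectrum of a Diophantine flat $2$-torus has Poissonian pair correlation, with a polynomial error rate. We give a short proof of their theorem.

The main step is a large values estimate for expanding horocycles. Its only dynamical input is exponential mixing on a single quotient of $\SL_2(\R)$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Consider a flat torus $\torus=\R^2/\Delta$, scaled to have area $4\pi^2$. Its Laplace eigenvalues $0=\lambda_0<\lambda_1\le\lambda_2\le\cdots$, listed with multiplicity, are the values on $\Z^2$ of a positive definite form
\[
B(\mathsf x,\mathsf y)=\sa\mathsf x^2+2\sbb\mathsf x\mathsf y+\scc\mathsf y^2,\qquad \sa\scc-\sbb^2=1 .
\]
Thus $\pi T+O(\sqrt T)$ of them are at most $T$. For vectors $v,w\in\R^2$ we write $B(v,w)$ for the symmetric bilinear form with $B(v,v)=B(v)$. The \emph{pair correlation function} of the spectrum is
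\[
R_\torus(\alpha,\beta,T)=\tfrac1T\,\#\{(j,k):j\ne k,\ \lambda_j,\lambda_k\le T,\ \alpha\le\lambda_j-\lambda_k\le\beta\}.
\]
Eskin, Margulis and Mozes showed that an explicit condition on $B$ forces Poissonian behavior.

\begin{thm}[\cite{EMM05}, Theorem 1.7]
If, for some $A\ge1$, the inequality
\begin{equation}\label{eq:dio}
\Bigl|\tfrac{\sbb}{\sa}-\tfrac{p_1}q\Bigr|+\Bigl|\tfrac{\scc}{\sa}-\tfrac{p_2}q\Bigr|>q^{-A}
\end{equation}
holds for all integers $p_1,p_2$ and $q\ge2$, then $R_\torus(\alpha,\beta,T)\to\pi^2(\beta-\alpha)$ as $T\to\infty$ whenever $0\notin[\alpha,\beta]$.
\end{thm}

Sarnak \cite{Sar} had obtained this limit for almost every torus. For inhomogeneous forms see Marklof \cite{Mar}, Margulis and Mohammadi \cite{MM}, and the effective work of Str\"ombergsson and Vishe \cite{SV}. Kim and Oh \cite{KO} recently gave a new proof, without a rate, of the counting theorem in \cite{EMM05}. A polynomial rate was established by Lindenstrauss, Mohammadi and Wang \cite[Thm.~1.2]{LMW23}, and it is their theorem that we prove here.

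Given $A$, $\delta$ and $T$, call a pair of primitive vectors $u_1,u_2\in\Z^2$ \emph{exceptional} if
\[
\norm{u_1},\norm{u_2}\le T^{\delta/A}\qquad\text{and}\qquad|B(u_1,u_2)|\le T^{-1+\delta}.
\]
For such a pair put
\[
M_T=\#\left\{(\ell_1,\ell_2)\in\tfrac12\Z^2:\begin{array}{l}\ell_1u_1\pm\ell_2u_2\in\Z^2,\quad B(\ell_1u_1\pm\ell_2u_2)\le T,\\ 4B(u_1,u_2)\ell_1\ell_2\in[\alpha,\beta]\end{array}\right\}.
\]
This does not depend on the order or the signs of $u_1,u_2$. If there is no exceptional pair, put $M_T=0$.

\begin{thm}\label{thm:main}
Let $A\ge10^3$, $A'=5A^2$ and $0<\delta\le1/10$. There are $\kappa=\kappa(\delta,A)>0$ and $T_0=T_0(\delta,A,B)$ with the following property. Suppose that $T\ge T_0$ and that \eqref{eq:dio} holds for all integers $p_1,p_2,q$ with $T^{\delta/A'}<q<T^\delta$. Then there is at most one exceptional pair up to order and signs, and for all $\alpha<\beta$,
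\[
\Bigl|R_\torus(\alpha,\beta,T)-\pi^2(\beta-\alpha)-\pi\,1_{[\alpha,\beta]}(0)-\frac{2M_T}{T}\Bigr|\le(1+|\alpha|+|\beta|)^2\,T^{-\kappa}.
\]
\end{thm}

The statement printed in \cite{LMW23} needs three small corrections, which are made above. The term $\pi1_{[\alpha,\beta]}(0)$ counts the coincidences $B(v)=B(-v)$. The factor $2$ is present because an exceptional pair contributes once in each order. Both can be seen on a rectangular torus with $0\in[\alpha,\beta]$: there $M_T(e_1,e_2)\sim\pi T$, while the fourfold multiplicity of the eigenvalues contributes $3\pi$ to $R_\torus$. Finally, $T_0$ has to depend on $\delta$, as the thresholds in the proof in \cite{LMW23} do. Indeed, the hypothesis is void when $T^\delta<2$, and the hexagonal torus then has no exceptional pair for large $T$, although $R_\torus(-1,1,T)\gg\log T$.

As in \cite{LMW23}, stronger hypotheses remove the term $M_T$. Let $R'_\torus$ be defined like $R_\torus$, with $\lambda_j\ne\lambda_k$ in place of $j\neq k$.

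\begin{coro}\label{cor}
Let $A\ge1$. There is $\kappa=\kappa(A)>0$ such that the following hold, with $E=(1+|\alpha|+|\beta|)^2T^{-\kappa}$.
\begin{enumerate}
\item If $|\sa m+\sbb n+\scc k|\gg\norm{(m,n,k)}^{-A}$ on $\Z^3\setminus\{0\}$, then
\[R_\torus(\alpha,\beta,T)=\pi^2(\beta-\alpha)+\pi1_{[\alpha,\beta]}(0)+O(E).\]
\item If $\sbb=0$ and $|\sa^2m+n|\gg\norm{(m,n)}^{-A}$ on $\Z^2\setminus\{0\}$, then
\[R'_\torus(\alpha,\beta,T)=\pi^2(\beta-\alpha)+O(E).\]
\end{enumerate}
\end{coro}

The proof in \cite{LMW23} rests on the effective equidistribution theorem of \cite{LMW22}. That theorem takes over a hundred pages, and its central part is a dimension bootstrap using a Margulis function and a projection theorem; the later work \cite{LMY} follows the same general plan. A further analysis with Margulis functions is made in \cite{LMW23} to control the cusp. We use none of this. Apart from elementary facts, we quote only Siegel's mean value formula and exponential mixing (Theorem~\ref{thm:mix}).

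We keep the idea, from \cite{EMM98,EMM05,LMW23}, of expressing the count through circular averages. Let $G=\SL_2(\R)$, let $\Gamma$ be the principal congruence subgroup of level $2$ in $\SL_2(\Z)$, and let $m$ be the invariant probability measure on $X=G/\Gamma$. Put
\[
a_t=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix},\qquad n_s=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad k_\theta=\begin{pmatrix}\cos\theta&\sin\theta\\-\sin\theta&\cos\theta\end{pmatrix}.
\]
We prove the following from scratch.

\begin{thm}\label{thm:equi}
For every $0<\sigma<1$ there is $0<\kappa_0<1$ with the following property. Let $g_1,g_2\in G$ and $t\ge1$, and suppose that
\begin{equation}\label{eq:far}
\norm{g_1^{-1}g_2-\lambda Q}>e^{-t/4}
\end{equation}
for all $\lambda\in\R$ and all $Q\in\Mat_2(\Z)$ with $\norm Q\le e^{\sigma t}$. Then, for bounded Lipschitz functions $f_1,f_2$ on $X$,
\begin{multline*}
\ave f_1(a_tk_\theta g_1\Gamma)f_2(a_tk_\theta g_2\Gamma)\,d\theta\\=\int f_1\,dm\int f_2\,dm+O\bigl(e^{-\kappa_0t}\lip{f_1}\lip{f_2}\bigr).
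\end{multline*}
The implied constant depends on $\sigma$, $\norm{g_1}$ and $\norm{g_2}$.
\end{thm}

This is much less general than the theorem of \cite{LMW22}, since the product structure is essential to our argument. For a related joint equidistribution theorem, see Blomer and Michel \cite{BM}.

Here is the idea. For $f$ of mean zero, regard $s\mapsto f(a_tn_sx)$ as a vector in $L^2[0,1]$ attached to the point $x$. By mixing, two such vectors are almost orthogonal when the distance between the points is well above $e^{-t}$ but below $e^{-(1-c)t}$. So a given bounded function correlates with only a few distinguishable points in each ball of radius $e^{-(1-c)t}$. Running the flow for time $ct/3$ keeps points from different balls distinguishable, and the estimate can then be applied again. After boundedly many rounds the remaining time is so short that $X$ itself has few distinguishable points. Hence a bounded function correlates with only $e^{\eps t}$ points in all (Proposition~\ref{prop:large}). A failure of Theorem~\ref{thm:equi} would produce far more such points. Many of them would then nearly coincide, which makes $g_1^{-1}g_2$ nearly rational.

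Several ingredients are borrowed. The drift of nearby orbits along $n_s$ is the mechanism of Ratner's joining theorem \cite{Rat83}. Combining Cauchy--Schwarz with mixing follows Venkatesh \cite{Ven}, and we use it in the manner of the Hal\'asz--Montgomery method \cite{Mon}. Moving a set of large values along the dynamics recalls \cite{BFLM}. Lemma~\ref{lem:one} is Margulis's thickening argument, and Lemma~\ref{lem:closing} is a closing lemma of the kind found in \cite{EMV,LMW22}. The new step, as far as we know, is the induction in \S\ref{sec:large}, which replaces the dimension bootstrap. The cusp needs no separate dynamics: in \S\ref{sec:main} it is handled by applying the counting result itself to primitive vectors.

\section{Notation and preliminaries}

Vectors carry the Euclidean norm and matrices the operator norm, so $\norm{h^{-1}}=\norm h$ for $h\in G$. Functions are real valued, and $\lip f$ is the sum of $\sup|f|$ and the Lipschitz constant of $f$.

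Let $d$ be the right invariant Riemannian metric on $G$ given by the Hilbert--Schmidt norm on the Lie algebra, and also the induced metric on $X$. Near the identity, $d(h,I)\asymp\norm{h-I}$. For $h\in G$ and $x,y\in X$ we have $d(hx,x)\le d(h,I)$ and
\begin{equation}\label{eq:metric}
\norm h^{-2}d(x,y)\le d(hx,hy)\le\norm h^2d(x,y).
\end{equation}
Put $\hgt(x)=\min\{\norm g:g\Gamma=x\}$. The function $\log\hgt$ is $1$-Lipschitz. By reduction theory $\hgt(g\Gamma)^{-1}$ is comparable to the length of a shortest nonzero vector of $g\Z^2$, and $m\{\hgt>Y\}\ll Y^{-2}$.

A set is \emph{$\rho$-separated} if its mutual distances exceed $\rho$. For $Y\ge1\ge\rho$, the set $\{g\in G:\norm g\le Y\}$ has Haar measure $O(Y^2)$ and a ball of radius $\rho$ has measure $\asymp\rho^3$. Hence
\begin{equation}\label{eq:pack}
\#E\ll Y^2\rho^{-3}
\end{equation}
for every $\rho$-separated subset $E$ of $\{\norm g\le Y\}$ or of $\{\hgt\le Y\}$.

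\subsection*{Siegel transforms}
Let $L\ge2$ be a parameter. Let $\mathcal P$ be the set of primitive vectors in $\Z^2$, and for $\nu\in(\Z/2\Z)^2$ let
\[
S_\nu=\{w\in\Z^2\setminus\{0\}:w\equiv\nu \ (\mathrm{mod}\ 2),\ \gcd(w)\le L\}.
\]
We call these five sets \emph{admissible}. They are $\Gamma$-invariant, so for admissible $S$ and compactly supported $F$ on $\R^2$ the formula $\widehat F^S(g\Gamma)=\sum_{w\in S}F(gw)$ defines a function on $X$.

\begin{lemma}\label{lem:siegel}
Let $S$ be admissible.
\begin{enumerate}
\item A compact convex symmetric set of area $\mathcal A$ contains $O(1+\mathcal A)$ points of $\mathcal P$ and $O(L+\mathcal A)$ points of $S$.
\item If $F$ is supported in $\{\norm v\le\rho\}$ with $\rho\ge1$, then $\lip{\widehat F^S}\ll L\rho^3\lip F$.
\item There is $\mathsf d(S)\in[0,1]$ such that $\int\widehat F^S\,dm=\mathsf d(S)\int F$ for all $F$. Moreover $\mathsf d(S_\nu)=\frac14+O(1/L)$.
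\end{enumerate}
\end{lemma}

\begin{proof}
(1) If the integer points of the set are collinear, at most two are primitive. Otherwise Pick's formula for their convex hull bounds their number by $2\mathcal A+2$. For $S$, sum $O(1+\mathcal A/\ell^2)$ over the values $\ell\le L$ of the gcd.

(2) If $d(h,I)\le1$, then by (1) only $O(L\rho^2)$ terms contribute to $\widehat F^S(g\Gamma)$ or $\widehat F^S(hg\Gamma)$. Each changes by $O(\rho\lip F\,d(h,I))$.

(3) Siegel's formula \cite{Sie} says that (3) holds for $\mathcal P$ with $\mathsf d(\mathcal P)=1/\zeta(2)$. Right multiplication by $\SL_2(\Z)$ preserves $m$ and permutes transitively the three classes of $\mathcal P$ modulo $2$, so each class contributes $1/(3\zeta(2))$. Thus $\mathsf d(S_\nu)$ is $\frac1{3\zeta(2)}\sum_{\ell\le L\text{ odd}}\ell^{-2}$ for $\nu\neq0$ and $\frac1{\zeta(2)}\sum_{\ell\le L\text{ even}}\ell^{-2}$ for $\nu=0$.
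\end{proof}

\subsection*{The Diophantine condition}
From here to the end of \S\ref{sec:main} the hypotheses of Theorem~\ref{thm:main} are in force, $T$ is large, and implied constants may depend on $\delta$, $A$ and $B$. Put
\[
H=T^{\delta/A},\qquad K=1+|\alpha|+|\beta|,\qquad\mathsf B=\begin{pmatrix}\sa&\sbb\\\sbb&\scc\end{pmatrix}.
\]

\begin{lemma}\label{lem:dio}
Let $T^{\delta/A'}\le D\le T^\delta/3$. Then $\norm{\mathsf B-\lambda Q}\gg D^{-A}$ for all $\lambda\in\R$ and all $Q\in\Mat_2(\Z)$ with $\norm Q\le D$.
\end{lemma}

\begin{proof}
We may assume that $\eps=\norm{\mathsf B-\lambda Q}\le\sa/2$. Then $Q_{11}\ne0$, and $Q_{12}/Q_{11}$ and $Q_{22}/Q_{11}$ are within $O(\eps)$ of $\sbb/\sa$ and $\scc/\sa$. Apply \eqref{eq:dio} with a multiple $q\in(D,2D]$ of $Q_{11}$.
\end{proof}

\begin{lemma}\label{lem:unique}
Up to order and signs there is at most one exceptional pair. Its two vectors are linearly independent.
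\end{lemma}

\begin{proof}
The second claim holds because $B(u)\gg1$ for $u\in\mathcal P$. To a pair $u_i=(\mathsf x_i,\mathsf y_i)$ attach the vector $\mathbf n=(\mathsf x_1\mathsf x_2,\mathsf x_1\mathsf y_2+\mathsf x_2\mathsf y_1,\mathsf y_1\mathsf y_2)$. Then $B(u_1,u_2)=\mu\cdot\mathbf n$, where $\mu=(\sa,\sbb,\scc)$. The entries of $\mathbf n$ are the coefficients of a product of two linear forms, so the line $\R\mathbf n$ determines the pair up to order and signs.

Suppose that two exceptional pairs give $\mathbf n\times\mathbf n'\ne0$. This integer vector has norm at most $2H^4$. The identity $\mu\times(\mathbf n\times\mathbf n')=(\mu\cdot\mathbf n')\mathbf n-(\mu\cdot\mathbf n)\mathbf n'$ shows that $\mu$ is within $O(H^2T^{-1+\delta})$ of the line it spans. Lemma~\ref{lem:dio} with $D=3H^4$ now gives $T^{-4\delta}\ll T^{-1+2\delta}$, which is false for large $T$.
\end{proof}

\section{Circular averages and values of the bilinear form}\label{sec:count}

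In this section we use Theorem~\ref{thm:equi} to count pairs of vectors whose gcds are small. Let $\kappa_0$ be given by that theorem for $\sigma=\delta/(2A')$, and fix
\[
L=H^{\kappa_0/40}.
\]
For admissible sets $S_1,S_2$ put
\[
\mathcal N(V)=\#\{(w_1,w_2)\in S_1\times S_2:B(w_1)+B(w_2)\le V,\ \alpha\le B(w_1,w_2)\le\beta\}.
\]

\begin{propos}\label{prop:count}
For all $\alpha<\beta$ and $H^2\le V\le T^{3/2}$,
\[
\mathcal N(V)=\pi^2\mathsf d(S_1)\mathsf d(S_2)(\beta-\alpha)V+O(K^2V/L).
\]
\end{propos}

Let $g_1=\mathsf B^{1/2}$ and $g_2=\omega g_1$, where $\omega=k_{\pi/2}$. Since $g^{-1}\omega=\omega g^{\mathsf T}$ for $g\in G$, we have $g_1^{-1}g_2=\omega\mathsf B$. For $H\le e^t\le T^2$ we have $e^{\sigma t}\le T^{\delta/A'}$, and Lemma~\ref{lem:dio} with $D=T^{\delta/A'}$ bounds the left side of \eqref{eq:far} from below by a constant times $H^{-1/5}$. Therefore
\begin{equation}\label{eq:range}
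\text{Theorem~\ref{thm:equi} applies to $g_1,g_2$ whenever $H\le e^t\le T^2$.}
\end{equation}

For $0\ne z\in\R^2$ let $h_z$ be the element $a_tk_\theta$ that maps $z$ to $e_2$. Thus $e^t=\norm z^2$, and
\[
h_zv=\bigl(v_1z_2-v_2z_1,\ \langle v,z\rangle/\norm z^2\bigr).
\]
For $w_1\ne0$ write $p=g_1w_1$ and $(\xi,\zeta)=h_pg_2w_2$. Then
\begin{equation}\label{eq:coords}
B(w_1)=\norm p^2,\qquad B(w_1,w_2)=\xi,\qquad B(w_2)=\xi^2\norm p^{-2}+\zeta^2\norm p^2 .
\end{equation}
We first treat a smoothed count.

\begin{lemma}\label{lem:smooth}
Let $H^2\le V\le T^{3/2}$. Let $F(\varrho,v)$ be a function on $\R\times\R^2$ that is supported in $[L^{-2},2]\times\{\norm v\le2L\}$ and has $\lip F\ll L^4$. Then
\[
\sum_{p\in g_1S_1}\ \sum_{w_2\in S_2}F\bigl(\norm p^2/V,\,h_pg_2w_2\bigr)=\pi\,\mathsf d(S_1)\mathsf d(S_2)\,V\int F+O(V/L).
\]
\end{lemma}

\begin{proof}
Let $f_\varrho$ be the transform of $F(\varrho,\cdot)$ with respect to $S_2$. By Lemma~\ref{lem:siegel}, the function $(\varrho,x)\mapsto f_\varrho(x)$ has Lipschitz norm $O(L^8)$. The sum in question is $\sum_{p\in g_1S_1}\Phi(p)$, where $\Phi(z)=f_{\norm z^2/V}(h_zg_2\Gamma)$. Note that $\Phi$ is supported in $V/L^2\le\norm z^2\le2V$.

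Put $\rho=L^{-9}$. Choose $F_0\ge0$ supported in the disc $\mathsf D$ of radius $\rho$ about $e_2$, with $\int F_0=1$ and $\lip{F_0}\ll\rho^{-3}$. We claim that
\begin{equation}\label{eq:bump}
\int_{\R^2}F_0(h_zp)\Phi(z)\,dz=\Phi(p)+O(1/L),
\end{equation}
and that the integral and $\Phi(p)$ both vanish unless $4\le\norm p^2\le3V$.

Suppose that $\norm z\ge1$ and $h_zp=(\xi,\zeta)\in\mathsf D$. Then $\norm p^2=\xi^2\norm z^{-2}+\zeta^2\norm z^2$, so $\norm z=(1+O(\rho))\norm p$. This gives the vanishing. If $\norm p\geq 2$, the same equation shows that each point of $\mathsf D$ equals $h_zp$ for exactly one $z$ with $\norm z\ge1$. Let $\vartheta$ be the angle from $p$ to $z$. Then
\[
h_zh_p^{-1}=\begin{pmatrix}\norm z\norm p^{-1}\cos\vartheta&\norm z\norm p\sin\vartheta\\-\norm z^{-1}\norm p^{-1}\sin\vartheta&\norm z^{-1}\norm p\cos\vartheta\end{pmatrix},
\]
and the second column is $h_zp\in\mathsf D$. Hence $\vartheta=O(\rho)$ and $h_zh_p^{-1}=I+O(\rho)$, so $\Phi(z)=\Phi(p)+O(L^8\rho)$. The Jacobian of $z\mapsto h_zp$ is $\norm p^2\norm z^{-2}|\cos2\vartheta|=1+O(\rho)$, and \eqref{eq:bump} follows.

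Sum \eqref{eq:bump} over the $O(V)$ relevant $p$ and pass to polar coordinates. Up to $O(V/L)$, the sum in the lemma equals
\[
\pi V\int_{L^{-2}}^2\ \ave\widehat F_0^{S_1}(a_tk_\theta g_1\Gamma)\,f_\varrho(a_tk_\theta g_2\Gamma)\,d\theta\,d\varrho,\qquad e^t=\varrho V.
\]
Here $H\le e^t\le T^2$ and $\lip{\widehat F_0^{S_1}}\ll L^{28}$. By \eqref{eq:range} and Lemma~\ref{lem:siegel}, the inner average is $\mathsf d(S_1)\mathsf d(S_2)\int F(\varrho,v)\,dv+O(L^{36}H^{-\kappa_0})$. The error is $O(1/L)$ by the choice of $L$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:count}]
Given $w_1\neq 0$, the vectors $w$ with $B(w)\le B(w_1)$ and $|B(w_1,w)|\le K$ form a convex symmetric set of area at most $4K$. Lemma~\ref{lem:siegel}(1) and symmetry give $\mathcal N(V)\ll(K+L)V$. This proves the proposition when $K>L$, so assume $K\le L$.

Put $\eps=L^{-2}$. By Lemma~\ref{lem:siegel}(1) again, the pairs with $B(w_1)\le2\eps V$ contribute
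\[
\ll\sum_{0<\norm{w_1}\ll\sqrt V/L}\bigl(L+K\sqrt V/\norm{w_1}\bigr)\ll KV/L.
\]
Choose $\eps^{-1}$-Lipschitz functions $\psi,\phi^\pm,\chi^\pm:\R\to[0,1]$ with
\begin{gather*}
1_{[2\eps,\infty)}\le\psi\le1_{[\eps,\infty)},\\
1_{[\alpha+\eps,\beta-\eps]}\le\phi^-\le1_{[\alpha,\beta]}\le\phi^+\le1_{[\alpha-\eps,\beta+\eps]},\\
1_{(-\infty,1-2\eps]}\le\chi^-\le1_{(-\infty,1-\eps]},\qquad1_{(-\infty,1]}\le\chi^+\le1_{(-\infty,1+\eps]}.
\end{gather*}
Then $F^\pm(\varrho,\xi,\zeta)=\psi(\varrho)\phi^\pm(\xi)\chi^\pm(\varrho(1+\zeta^2))$ satisfies the hypotheses of Lemma~\ref{lem:smooth}; let $\Sigma^\pm$ be the corresponding sums. With $\varrho=\norm p^2/V$, equation \eqref{eq:coords} gives
\[
\frac{B(w_1)+B(w_2)}V=\varrho(1+\zeta^2)+\frac{\xi^2}{\varrho V^2}.
\]
The last term lies in $[0,\eps]$ if $\varrho\ge\eps$ and $|\xi|\le K$. Therefore
\[
\Sigma^-\le\mathcal N(V)\le\Sigma^++O(KV/L).
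\]
The region $\{(\varrho,\zeta):\varrho>0,\ \varrho(1+\zeta^2)\le\tau\}$ has area $\pi\tau$, and for $\tau\le2$ its part with $\varrho\le2\eps$ has area $O(\sqrt\eps)$. So $\int F^\pm=\pi(\beta-\alpha)+O(K/L)$, and Lemma~\ref{lem:smooth} completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

The uniqueness assertion is Lemma~\ref{lem:unique}. We may assume $K\le T$, since otherwise every term on the left side of the asserted inequality is $O(K)=O(K^2/T)$.

Given $v_1\ne v_2$ in $\Z^2$, put $w_1=v_1+v_2$ and $w_2=v_1-v_2$. Then $B(v_1)-B(v_2)=B(w_1,w_2)$, and the numbers $4B(v_i)$ are $B(w_1)+B(w_2)\pm2B(w_1,w_2)$. Hence $TR_\torus(\alpha,\beta,T)$ is the number of pairs $w_1,w_2\in\Z^2$ with $w_2\ne0$ and
\begin{equation}\label{eq:sol}
\begin{gathered}
w_1\equiv w_2\ (\mathrm{mod}\ 2),\qquad\alpha\le B(w_1,w_2)\le\beta,\\
B(w_1)+B(w_2)+2|B(w_1,w_2)|\le4T.
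\end{gathered}
\end{equation}
Those with $w_1=0$ number $1_{[\alpha,\beta]}(0)\,\pi T+O(\sqrt T)$. For the others write $w_i=m_iu_i$ with $m_i\ge1$ and $u_i\in\mathcal P$. We divide them into four classes.

\subsection*{Small multiples}
Suppose that $m_1,m_2\le L$. For each $\nu$, the number of solutions in $S_\nu\times S_\nu$ lies between $\mathcal N(4T-2K)$ and $\mathcal N(4T)$. By Proposition~\ref{prop:count} and Lemma~\ref{lem:siegel}(3), the total over the four values of $\nu$ is
\[
\pi^2(\beta-\alpha)T+O(K^2T/L).
\]

In the other three classes $\max(m_1,m_2)>L$.

\subsection*{Long primitive vectors}
Suppose that $\max(\norm{u_1},\norm{u_2})>H$. Split into $O(\log^4T)$ dyadic boxes
\[
L_i\le m_i<2L_i,\qquad U_i\le\norm{u_i}<2U_i,\qquad\text{where }L_iU_i\ll\sqrt T.
\]
By symmetry assume $U_1\ge U_2$, so that $U_1>H/2$. A solution in the box satisfies
\[
|B(u_1,u_2)|\le\eps:=K/(L_1L_2)\le2K/L.
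\]
Let $n$ be the number of primitive pairs of the given sizes satisfying this inequality. For fixed $u_2$, the vector $u_1$ lies in a convex symmetric set of area $O(\eps U_1/U_2)$. So Lemma~\ref{lem:siegel}(1) gives
\[
n\ll U_2^2+\eps U_1U_2.
\]
On the other hand, apply Proposition~\ref{prop:count} with $S_1=S_2=\mathcal P$, the interval $[-\eps,\eps]$, and $V$ a large constant times $U_1^2$. This gives $n\ll K^2U_1^2/L$. Since the minimum of two numbers is at most their geometric mean,
\[
n\ll\eps U_1U_2+\min(U_2^2,\,K^2U_1^2/L)\ll KL^{-1/2}U_1U_2.
\]
There are $L_1L_2$ choices of $(m_1,m_2)$. The whole class therefore has $O(KTL^{-1/2}\log^4T)$ elements.

\subsection*{Short pairs that are not exceptional}
Suppose that $\norm{u_1},\norm{u_2}\le H$ and $|B(u_1,u_2)|>T^{-1+\delta}$. Then $m_1m_2\le KT^{1-\delta}$ and $m_1\ll\sqrt T$. This class has $O(H^4KT^{1-\delta}\log T)=O(KT^{1-\delta/2})$ elements.

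\subsection*{The exceptional pair}
The last class is empty unless an exceptional pair exists, in which case we fix one and call it $u_1,u_2$. By Lemma~\ref{lem:unique}, the class then consists of all but $O(L^2)$ of the solutions with $w_1,w_2\neq0$ that lie in $\Z u_1\times\Z u_2$ or in $\Z u_2\times\Z u_1$. The two sets contribute equally, because \eqref{eq:sol} is symmetric in $w_1,w_2$. In the first, write $w_i=2\ell_iu_i$. Then $v_1,v_2=\ell_1u_1\pm\ell_2u_2$, and \eqref{eq:sol} becomes the list of conditions defining $M_T$. Only $O(\sqrt T)$ of the pairs counted by $M_T$ have $\ell_1\ell_2=0$. So the class has $2M_T+O(\sqrt T)$ elements.

\medskip
Adding the contributions proves Theorem~\ref{thm:main} with $\kappa=\delta\kappa_0/(100A)$, once $T_0$ is large enough. \qed

\subsection*{Proof of Corollary~\ref{cor}}
In both cases the left side of \eqref{eq:dio} is $\gg q^{-A-1}$. So Theorem~\ref{thm:main} applies for large $T$, with $\delta=1/10$ and $\max(A+2,10^3)$ in place of $A$. In case (1), primitive vectors of norm at most $H$ satisfy $|B(u_1,u_2)|\gg T^{-2\delta}$, so there is no exceptional pair. In case (2) the exceptional pair is $e_1,e_2$, and $M_T=1_{[\alpha,\beta]}(0)\,\pi T+O(\sqrt T)$. As $\sa^2$ is irrational, all coincidences between eigenvalues come from sign changes of the coordinates. Hence $R_\torus-R'_\torus=3\pi1_{[\alpha,\beta]}(0)+O(T^{-1/2})$. \qed

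\section{Equidistribution in one factor}

It remains to prove Theorem~\ref{thm:equi}. From now on implied constants are absolute unless we say otherwise. We quote the following classical result.

\begin{thm}[Exponential mixing; \cite{Rat87}, {\cite[\S2.4]{KM}}]\label{thm:mix}
There is $0<c_0\le1/4$ such that, for all $g\in G$ and all bounded Lipschitz $f_1,f_2$ on $X$,
\[
\int f_1(gx)f_2(x)\,dm(x)=\int f_1\,dm\int f_2\,dm+O\bigl(\norm g^{-c_0}\lip{f_1}\lip{f_2}\bigr).
\]
\end{thm}

This is often stated for smooth functions, with Sobolev norms of some order $l$. To get the form above, convolve $f_i$ with a bump function of radius $\rho$ on $G$. That changes $f_i$ by $O(\rho\lip{f_i})$ and gives Sobolev norm $O(\rho^{-l}\lip{f_i})$. Then take $\rho$ to be a small negative power of $\norm g$.

\begin{lemma}\label{lem:move}
Let $Z$ be $X$, or $X\times X$ with the diagonal action of $G$. Let $z\in Z$ and $0\le r\le t$.
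\begin{enumerate}
\item If $F$ is a function on $[0,1]\times Z$ with $\lip F\le1$, and $h\in G$, then
\[
\int_0^1F(s,a_tn_shz)\,ds=\int_0^1F(s,a_tn_sz)\,ds+O(d(h,I)).
\]
\item If $F$ is a function on $Z$ with $\lip F\le1$, then
\[
\int_0^{2\pi}F(a_tk_\theta z)\,d\theta=\int_0^{2\pi}\!\!\int_0^1F(a_{t-r}n_sa_rk_\theta z)\,ds\,d\theta+O(e^{-r}).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
If $b=I+O(\rho)$ is lower triangular, then $a_tba_{-t}=I+O(\rho)$. We use this in both parts.

(1) We may assume that $\rho=d(h,I)$ is small. Then $n_sh=b_sn_{\tilde s}$, where $b_s=I+O(\rho)$ is lower triangular and $\tilde s=(h_{12}+sh_{22})/(h_{11}+sh_{21})$. Since $\tilde s=s+O(\rho)$ and $d\tilde s/ds=1+O(\rho)$, the claim follows by changing variables.

(2) Fix $s$ and put $\vartheta=\arctan(se^{-r})$. Then $a_{t-r}n_sa_r=a_tn_{\tan\vartheta}=a_tbk_\vartheta$, where $b=I+O(e^{-r})$ is lower triangular. Drop $b$ and translate $\theta$ by $\vartheta$.
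\end{proof}

\begin{lemma}\label{lem:one}
There is $0<c_1<1$ such that the following hold for $x\in X$ and $t\ge0$, with $E=\hgt(x)^8e^{-c_1t}$.
\begin{enumerate}
\item $\int_0^1F(s,a_tn_sx)\,ds=\int_0^1\!\int F(s,y)\,dm(y)\,ds+O(E\lip F)$ for $F$ on $[0,1]\times X$.
\item $\ave f(a_tk_\theta x)\,d\theta=\int f\,dm+O(E\lip f)$ for $f$ on $X$.
\item For $Y\ge1$, the sets $\{s\in[0,1]:\hgt(a_tn_sx)>Y\}$ and $\{\theta\in[0,2\pi]:\hgt(a_tk_\theta x)>Y\}$ have measure $O(Y^{-2}+E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Assume $\lip F\le1$, and normalize Haar measure on $G$ to agree locally with $m$. Let $\psi\ge0$ be supported in the ball of radius $\rho\le1$ about $I$, with integral $1$ and $\lip\psi\ll\rho^{-4}$. Write $x=g\Gamma$ with $\norm g=\hgt(x)$, and put $\Psi(h\Gamma)=\sum_{\gamma\in\Gamma}\psi(h\gamma g^{-1})$. If the terms for $\gamma$ and $\gamma'$ are both nonzero, then $\norm{\gamma^{-1}\gamma'}\ll\norm g^2$. So $O(\norm g^8)$ terms are nonzero at any point, and $\lip\Psi\ll\rho^{-4}\hgt(x)^8$. Averaging Lemma~\ref{lem:move}(1) against $\psi(h)$ gives
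\[
\int_0^1F(s,a_tn_sx)\,ds=\int_0^1\!\!\int F(s,a_tn_sy)\Psi(y)\,dm(y)\,ds+O(\rho).
\]
Apply Theorem~\ref{thm:mix}, noting that $\norm{a_tn_s}\ge e^{t/2}$, and take $\rho=e^{-c_0t/10}$.

(2) Use Lemma~\ref{lem:move}(2) with $r=c_1t/20$, and apply (1) at the points $a_rk_\theta x$, whose heights are at most $e^{r/2}\hgt(x)$. This gives (2) after we replace $c_1$ by $c_1/20$.

(3) Apply (1) and (2) to $\min\{1,\max\{0,\log(e\hgt/Y)\}\}$. This function has bounded Lipschitz norm and integral $O(Y^{-2})$.
\end{proof}

\section{Large values along expanding horocycles}\label{sec:large}

Fix a function $f$ on $X$ with $\int f\,dm=0$ and $\lip f\le1$; no constant in this section depends on $f$. For measurable $\phi:[0,1]\to[-1,1]$ put
\[
I_t(x,\phi)=\int_0^1\phi(s)f(a_tn_sx)\,ds,
\]
and define the set of large values
\[
\mathcal E_t(\eta,\phi)=\{x\in X:\hgt(x)\le1/\eta,\ |I_t(x,\phi)|\ge\eta\}.
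\]

\begin{propos}\label{prop:large}
For every $\eps>0$ there are $\kappa_1>0$ and $t_1$ such that, for all $t\ge t_1$ and all $\phi$, the set $\mathcal E_t(e^{-\kappa_1t},\phi)$ can be covered by at most $e^{\eps t}$ balls of radius $e^{-t/2}$.
\end{propos}

Put $c=c_1/11$. We begin with almost orthogonality.

\begin{lemma}\label{lem:orth}
Suppose that $\hgt(x)\le e^{ct}$ and that $d(x,x')=Je^{-t}$ with $1\le J\le2e^{ct}$. Then
\[
\int_0^1f(a_tn_sx)f(a_tn_sx')\,ds\ll J^{-c_0}.
\]
\end{lemma}

\begin{proof}
We may assume that $t$ is large. Write $x'=(I+w)x$ with $I+w\in G$ and $\norm w\asymp Je^{-t}$. Then $a_tn_sx'=h_sa_tn_sx$, where
\[
h_s=a_tn_s(I+w)n_{-s}a_{-t}.
\]
The upper right entry of $h_s$ is
\[
P(s)=e^t\bigl(w_{12}+(w_{22}-w_{11})s-w_{21}s^2\bigr).
\]
Since $w_{11}+w_{22}=-\det w=O(\norm w^2)$, the largest coefficient of $P$ has size $\asymp J$. The other entries of $h_s$, and their derivatives in $s$, are $O(1)$. So $h_s$ and its derivative have norm $O(J)$, and by \eqref{eq:metric} the function $F(s,y)=f(y)f(h_sy)$ has $\lip F\ll J^2$. By Lemma~\ref{lem:one}(1) and Theorem~\ref{thm:mix}, the integral equals
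\[
\int_0^1\!\!\int f(y)f(h_sy)\,dm(y)\,ds+O\bigl(J^2e^{8ct-c_1t}\bigr)\ll\int_0^1|P(s)|^{-c_0}\,ds+e^{-ct}.
\]
For $\tau\le1$, the set of $s\in[0,1]$ with $|P(s)|\le\tau J$ has measure $O(\sqrt\tau)$, because $\deg P\le2$. As $c_0<1/2$, the last integral is $O(J^{-c_0})$.
\end{proof}

Let $\mathsf N(t,\eta)$ be the largest cardinality of an $e^{-(1-c)t}$-separated subset of $\mathcal E_t(\eta,\phi)$, the maximum being taken over all $\phi$. By \eqref{eq:pack},
\begin{equation}\label{eq:trivial}
\mathsf N(t,\eta)\ll\eta^{-2}e^{3t}.
\end{equation}

\begin{lemma}\label{lem:step}
There is an absolute constant $C_1$ such that, if $e^{-t/C_1}\le\eta\le1/C_1$, then
\[
\mathsf N(t,\eta)\le32\,\eta^{-3}\,\mathsf N\bigl((1-\tfrac c3)t,\ \tfrac\eta2\bigr).
\]
\end{lemma}

\begin{proof}
Put $r=ct/3$ and $t'=t-r$. Taking $C_1$ large makes $\eta$ as small as we wish, and makes $e^{-r}$ smaller than any prescribed power of $\eta$. Let $E\subset\mathcal E_t(\eta,\phi)$ be $e^{-(1-c)t}$-separated.

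\emph{Step 1: move $E$ by the flow.} Extend $\phi$ by zero, and for $s_0\in[0,1]$ put $\phi_{s_0}(s)=\phi(s_0+se^{-r})$. Since $a_{t'}n_sa_rn_{s_0}=a_tn_{s_0+se^{-r}}$, we have
\[
\Bigl|I_t(x,\phi)-\int_0^1I_{t'}(a_rn_{s_0}x,\phi_{s_0})\,ds_0\Bigr|\le e^{-r}.
\]
So for each $x\in E$, the integrand has absolute value at least $\eta/2$ on a set of measure at least $\eta/2-e^{-r}$. By Lemma~\ref{lem:one}(3), the set of $s_0$ with $\hgt(a_rn_{s_0}x)>2/\eta$ has measure $O(\eta^2+\eta^{-8}e^{-c_1r})=O(\eta^2)$. Thus $a_rn_{s_0}x\in\mathcal E_{t'}(\eta/2,\phi_{s_0})$ for a set of $s_0$ of measure at least $\eta/4$. By Fubini's theorem there is a single $s_0$ for which
\[
E'=a_rn_{s_0}E\cap\mathcal E_{t'}(\eta/2,\phi_{s_0})\qquad\text{satisfies}\qquad\#E'\ge\tfrac\eta4\,\#E.
\]
Since $\norm{a_rn_{s_0}}^2\le3e^r$, it follows from \eqref{eq:metric} that the mutual distances in $E'$ exceed
\begin{equation}\label{eq:sep}
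\tfrac13e^{-r}e^{-(1-c)t}=\tfrac13e^{r}e^{-t'}.
\end{equation}

\emph{Step 2: bound the clusters.} Let $x_1,\dots,x_n$ be the points of $E'$ in some closed ball of radius $e^{-(1-c)t'}$. Their heights are at most $2/\eta\le e^{ct'}$. By \eqref{eq:sep}, Lemma~\ref{lem:orth} applies to any two of them at time $t'$, with $J\ge e^r/3$. Let $\epsilon_j$ be the sign of $I_{t'}(x_j,\phi_{s_0})$. By Cauchy--Schwarz,
\[
\Bigl(\frac{n\eta}2\Bigr)^2\le\int_0^1\Bigl(\sum_j\epsilon_jf(a_{t'}n_sx_j)\Bigr)^2ds\le n+O(n^2e^{-c_0r})\le n+\frac{n^2\eta^2}8 .
\]
Hence $n\le8\eta^{-2}$.

A maximal $e^{-(1-c)t'}$-separated subset of $E'$ has at most $\mathsf N(t',\eta/2)$ points, and the closed balls of radius $e^{-(1-c)t'}$ about them cover $E'$. Therefore $\frac\eta4\#E\le\#E'\le8\eta^{-2}\mathsf N(t',\eta/2)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:large}]
Choose $k$ with $(1-c/3)^k\le\eps/4$. Then choose $\kappa_1>0$ so that $\kappa_1<(1-c/3)^k/C_1$ and $(3k+2)\kappa_1<\eps/4$. Put $\eta=e^{-\kappa_1t}$. For large $t$ we may apply Lemma~\ref{lem:step} $k$ times in succession, and then \eqref{eq:trivial}. This gives
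\[
\mathsf N(t,\eta)\ll_k\eta^{-3k-2}e^{3\eps t/4},
\]
so $\mathsf N(t,\eta)\le e^{\eps t}$ for large $t$. A maximal $e^{-(1-c)t}$-separated subset of $\mathcal E_t(\eta,\phi)$ supplies the centers of the required balls.
\end{proof}

\section{Proof of Theorem~\ref{thm:equi}}

We need one more lemma, which is linear algebra.

\begin{lemma}\label{lem:closing}
Let $g\in G$, $Y\ge1$ and $0<\rho\le1$. Let $\mathcal G\subset\Gamma$ consist of more than $6Y$ elements of norm at most $Y$, and suppose that the points $\gamma g\Gamma$, $\gamma\in\mathcal G$, are within distance $\rho$ of one another. Then there are $\lambda\in\R$ and $Q\in\Mat_2(\Z)$ with
\[
\norm Q\ll Y^6\qquad\text{and}\qquad\norm{g-\lambda Q}\ll Y^8\rho.
\]
The implied constants depend on $\norm g$.
\end{lemma}

\begin{proof}
We may assume that $Y^8\rho$ is small, since otherwise $Q=0$ will do. Fix $\gamma_0\in\mathcal G$. For each $\gamma\in\mathcal G$ there is $\tau'\in\Gamma$ with $\gamma_0g\tau'=(I+O(\rho))\gamma g$. With $\tau=\gamma_0^{-1}\gamma$, this gives
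\begin{equation}\label{eq:conj}
\norm\tau,\norm{\tau'}\ll Y^2\qquad\text{and}\qquad\norm{\tau g-g\tau'}\ll Y^2\rho.
\end{equation}

We claim that two of the matrices $\tau$ do not commute. One of them, say $\tau_1$, is not scalar, so its centralizer in $\Mat_2(\R)$ is $\R I+\R\tau_1$. If all the $\tau$ commuted with it, $\mathcal G$ would lie in the plane $\gamma_0(\R I+\R\tau_1)$. Two of the matrix entries are coordinates on this plane, and $\det-1$ is a nonzero polynomial of degree at most $2$ in them. Such a polynomial has at most $2(2Y+1)\le6Y$ integer zeros in $[-Y,Y]^2$, a contradiction.

So let $\tau_1\tau_2\ne\tau_2\tau_1$, and consider the linear map
\[
\mathcal L(W)=(\tau_1W-W\tau_1',\ \tau_2W-W\tau_2'),\qquad W\in\Mat_2(\R).
\]
Its matrix has integer entries of size $O(Y^2)$. The nonzero eigenvalues of $\mathcal L^{\mathsf T}\mathcal L$ are $O(Y^4)$, there are at most four of them, and their product is a positive integer. Hence every nonzero singular value of $\mathcal L$ is $\gg Y^{-6}$. By \eqref{eq:conj} there is $W_0\in\ker\mathcal L$ with $\norm{g-W_0}\ll Y^8\rho$. In particular $W_0$ is invertible.

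For any $W\in\ker\mathcal L$, the matrix $WW_0^{-1}$ commutes with both $\tau_1$ and $\tau_2$, so it is scalar. Thus $\ker\mathcal L=\R W_0$ and $\mathcal L$ has rank $3$. By Cramer's rule the kernel is spanned by an integer matrix $Q$ whose entries are $3\times3$ minors of $\mathcal L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:equi}]
Implied constants may now depend on $\sigma$, $\norm{g_1}$ and $\norm{g_2}$, and we may assume that $t$ is large. By Lemma~\ref{lem:one}(2) the theorem holds when $f_2$ is constant. So we may assume that $\int f_2\,dm=0$ and $\lip{f_1},\lip{f_2}\le1$.

Put $g=g_1^{-1}g_2$, $r=\sigma t/100$ and $t'=t-r$. Let $\kappa_1$ be given by Proposition~\ref{prop:large} for $\eps=\sigma/400$, and put
\[
\kappa_0=\min\{\kappa_1/2,\ c_1\sigma/20000\},\qquad\eta=e^{-\kappa_0t}.
\]
Thus $\eta\ge e^{-\kappa_1t'}$ and $\eta\ge e^{-c_1r/200}$. Suppose that the average in the theorem exceeds $4\eta$ in absolute value. We will contradict \eqref{eq:far}.

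\emph{Step 1: many points correlate with one function.} For $x_1,x_2\in X$ put
\[
\mathcal J(x_1,x_2)=\int_0^1f_1(a_{t'}n_sx_1)f_2(a_{t'}n_sx_2)\,ds.
\]
By Lemma~\ref{lem:move}(2), we have
\begin{equation}\label{eq:J}
|\mathcal J(a_rk_\theta g_1\Gamma,\ a_rk_\theta g_2\Gamma)|\ge2\eta
\end{equation}
for a set of $\theta\in[0,2\pi]$ of measure $\gg\eta$. By Lemma~\ref{lem:one}(3), after discarding a set of measure $O(\eta^2)$, both points in \eqref{eq:J} have height at most $1/(2\eta)$. For the remaining $\theta$ write, measurably in $\theta$,
\[
a_rk_\theta g_1=h_\theta\gamma_\theta,\qquad\norm{h_\theta}\le1/\eta,\quad\gamma_\theta\in\Gamma.
\]
The two points in \eqref{eq:J} are then $h_\theta\Gamma$ and $h_\theta\gamma_\theta g\Gamma$.

By \eqref{eq:pack}, the set $\{\norm h\le1/\eta\}$ is covered by $O(\eta^{-8})$ balls of radius $\eta^2$ centered in it. So there are $h$ with $\norm h\le1/\eta$ and a set $\Theta$ of measure $\gg\eta^9$ on which $d(h_\theta,h)\le\eta^2$. For $\theta\in\Theta$ put $y_\theta=h\gamma_\theta g\Gamma$. Then $\hgt(y_\theta)\le1/\eta$, and Lemma~\ref{lem:move}(1) gives $|\mathcal J(h\Gamma,y_\theta)|\ge\eta$. In the notation of \S\ref{sec:large}, with $f=f_2$, this says that
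\[
y_\theta\in\mathcal E_{t'}(\eta,\phi),\qquad\text{where }\phi(s)=f_1(a_{t'}n_sh\Gamma).
\]
The function $\phi$ does not depend on $\theta$.

\emph{Step 2: many of these points nearly coincide.} By Proposition~\ref{prop:large}, the points $y_\theta$ are covered by at most $e^{\eps t'}\le e^{r/4}$ balls of radius $e^{-t'/2}$. So there is $\Theta'\subset\Theta$ of measure $\gg\eta^9e^{-r/4}$ on which $y_\theta$ stays in one such ball. Put $\mathcal G=\{\gamma_\theta:\theta\in\Theta'\}$. By \eqref{eq:metric}, the points $\gamma g\Gamma$ with $\gamma\in\mathcal G$ are within $2\eta^{-2}e^{-t'/2}\le e^{-t/3}$ of one another.

If $\theta,\theta'\in\Theta$ and $\gamma_\theta=\gamma_{\theta'}$, then $a_rk_{\theta-\theta'}a_{-r}=h_\theta h_{\theta'}^{-1}$ is bounded, so $|\sin(\theta-\theta')|\ll e^{-r}$. Each element of $\mathcal G$ thus comes from a set of $\theta$ of measure $O(e^{-r})$. It follows that
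\[
\#\mathcal G\gg\eta^9e^{3r/4}\ge e^{7r/10},\qquad\text{while}\qquad\norm{\gamma_\theta}\ll\eta^{-1}e^{r/2}\le e^{3r/5}.
\]
Hence Lemma~\ref{lem:closing} applies with $Y=e^{2r/3}$ and $\rho=e^{-t/3}$. It gives $\lambda$ and $Q$ with $\norm Q\ll e^{4r}$ and $\norm{g-\lambda Q}\ll e^{6r-t/3}$. Since $r=\sigma t/100$, for large $t$ we get $\norm Q\le e^{\sigma t}$ and $\norm{g-\lambda Q}\le e^{-t/4}$. This contradicts \eqref{eq:far}.
\end{proof}

\begin{thebibliography}{LMW23}

\bibitem[BM]{BM} V.~Blomer and P.~Michel, \emph{The unipotent mixing conjecture}, arXiv:2305.02287.

\bibitem[BFLM]{BFLM} J.~Bourgain, A.~Furman, E.~Lindenstrauss and S.~Mozes, \emph{Stationary measures and equidistribution for orbits of nonabelian semigroups on the torus}, J. Amer. Math. Soc. \textbf{24} (2011), 231--280.

\bibitem[EMV]{EMV} M.~Einsiedler, G.~Margulis and A.~Venkatesh, \emph{Effective equidistribution for closed orbits of semisimple groups on homogeneous spaces}, Invent. Math. \textbf{177} (2009), 137--212.

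\bibitem[EMM98]{EMM98} A.~Eskin, G.~Margulis and S.~Mozes, \emph{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math. \textbf{147} (1998), 93--141.

\bibitem[EMM05]{EMM05} A.~Eskin, G.~Margulis and S.~Mozes, \emph{Quadratic forms of signature $(2,2)$ and eigenvalue spacings on rectangular $2$-tori}, Ann. of Math. \textbf{161} (2005), 679--725.

\bibitem[KO]{KO} W.~Kim and H.~Oh, \emph{Quantitative Oppenheim in signature $(2,2)$ via determinant values}, arXiv:2607.18037.

\bibitem[KM]{KM} D.~Kleinbock and G.~Margulis, \emph{Bounded orbits of nonquasiunipotent flows on homogeneous spaces}, Amer. Math. Soc. Transl. Ser.~2 \textbf{171} (1996), 141--172.

\bibitem[LMW22]{LMW22} E.~Lindenstrauss, A.~Mohammadi and Z.~Wang, \emph{Effective equidistribution for some one parameter unipotent flows}, arXiv:2211.11099.

\bibitem[LMW23]{LMW23} E.~Lindenstrauss, A.~Mohammadi and Z.~Wang, \emph{Quantitative equidistribution and the local statistics of the spectrum of a flat torus}, arXiv:2305.18261 (we refer to the version of May 2023).

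\bibitem[LMY]{LMY} E.~Lindenstrauss, A.~Mohammadi and L.~Yang, \emph{Polynomially effective equidistribution for unipotent orbits in products of $\SL_2$ factors}, arXiv:2601.09983.

\bibitem[MM]{MM} G.~Margulis and A.~Mohammadi, \emph{Quantitative version of the Oppenheim conjecture for inhomogeneous quadratic forms}, Duke Math. J. \textbf{158} (2011), 121--160.

\bibitem[Mar]{Mar} J.~Marklof, \emph{Pair correlation densities of inhomogeneous quadratic forms}, Ann. of Math. \textbf{158} (2003), 419--471.

\bibitem[Mon]{Mon} H.~L.~Montgomery, \emph{Topics in multiplicative number theory}, Lecture Notes in Math. \textbf{227}, Springer, 1971.

\bibitem[Rat83]{Rat83} M.~Ratner, \emph{Horocycle flows, joinings and rigidity of products}, Ann. of Math. \textbf{118} (1983), 277--313.

\bibitem[Rat87]{Rat87} M.~Ratner, \emph{The rate of mixing for geodesic and horocycle flows}, Ergodic Theory Dynam. Systems \textbf{7} (1987), 267--288.

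\bibitem[Sar]{Sar} P.~Sarnak, \emph{Values at integers of binary quadratic forms}, CMS Conf. Proc. \textbf{21} (1997), 181--203.

\bibitem[Sie]{Sie} C.~L.~Siegel, \emph{A mean value theorem in geometry of numbers}, Ann. of Math. \textbf{46} (1945), 340--347.

\bibitem[SV]{SV} A.~Str\"ombergsson and P.~Vishe, \emph{An effective equidistribution result for $\SL(2,\R)\ltimes(\R^2)^{\oplus k}$ and application to inhomogeneous quadratic forms}, arXiv:1811.10340.

\bibitem[Ven]{Ven} A.~Venkatesh, \emph{Sparse equidistribution problems, period bounds and subconvexity}, Ann. of Math. \textbf{172} (2010), 989--1094.

\end{thebibliography}

\end{document}
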